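# The square-root law for the response of the quadratic family

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that linear response fails at almost every stochastic parameter of the quadratic family, even in the sense of Whitney, and we determine what replaces it. The increment of the average of a Hölder observable, divided by the square root of the parameter increment, has a limiting distribution over logarithmic scales. Unless the observable has the same average on all cycles in the attractor, this distribution has no atoms and has unbounded support. Thus the response has exponent exactly 1/2, but is not 1/2-Hölder. The proof rests on an explicit response formula with a power-saving error.

## 1. Introduction

Let $f_t(x)=t-x^2$. Let $\mathcal S$ be the set of $t\in(1,2)$ for which $f_t$ has an absolutely continuous invariant probability $\mu_t=\rho_t\,dx$. This set has positive measure. Write $K_t=\operatorname{supp}\mu_t$ and
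$$R_\phi(t)=\int\phi\,d\mu_t .$$
Ruelle [R1] suggested that $R_\phi$ might be differentiable in the sense of Whitney, that is, along a large subset of $\mathcal S$. As explained in [Ba], such a subset should have density one, or at least positive density, at the parameter considered.

**Previous results.** The best known bounds are due to Baladi, Benedicks and Schnellmann [BBS]. For almost every $t\in\mathcal S$, every $\Gamma>4$ and every $\phi\in C^{1/2}$, they prove
$$|R_\phi(s)-R_\phi(t)|\le C|s-t|^{1/2}\,\bigl|\log|s-t|\bigr|^\Gamma\tag{1.1}$$
for $s$ in a set of density one at $t$. At each of the countably many mixing Misiurewicz–Thurston parameters, they find an observable and a sequence $s\to t$ with
$$C^{-1}|s-t|^{1/2}\le|R_\phi(s)-R_\phi(t)|\le C|s-t|^{1/2}.\tag{1.2}$$
They ask whether the logarithm in (1.1) can be removed. They also conjecture that (1.2), perhaps with logarithms, extends to parameters with generic recurrence.

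Baladi and Smania [BS2] ask whether (1.2) can hold on a set of density one at a Misiurewicz–Thurston parameter. They also propose finding a probabilistic description of the breakdown of $C^{1/2}$ regularity, analogous to the theorem of de Lima and Smania for piecewise expanding maps [dLS]. The invariance principle of [ABP] was proved as a step in that direction. To my knowledge, no lower bound was known at typical parameters, and Whitney differentiability on a set of positive measure had not been excluded.

**Results.** Call $\phi$ *nondegenerate at $t$* if it has different averages on some two periodic orbits in $K_t$. Let $Y$ be a measurable function defined on a set of density one at $0$. We say that $Y$ has *logarithmic distribution* $\nu$ if
$$\lim_{\varepsilon\to0}\frac1{2\log(1/\varepsilon)}\int_{\varepsilon<|h|<1}F(Y(h))\,\frac{dh}{|h|}=\int F\,d\nu$$
for every bounded continuous $F$, where the integral is restricted to the domain of $Y$.

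**Theorem A.** *For almost every $t\in\mathcal S$ and every Hölder function $\phi:[-2,2]\to\mathbb R$, the function*
$$\delta\longmapsto\frac{R_\phi(t+\delta)-R_\phi(t)}{|\delta|^{1/2}}$$
*has a logarithmic distribution. If $\phi$ is nondegenerate at $t$, this distribution has no atoms and has unbounded support. In that case, for every measurable $\Omega\subset\mathcal S$:*

*(a) If $\Omega$ has positive lower density at $t$, then (1.2) holds along a sequence in $\Omega\setminus\{t\}$ tending to $t$. In particular, $R_\phi|_\Omega$ is not differentiable at $t$.*

*(b) If $\Omega$ has density one at $t$, then*
$$\limsup_{\Omega\ni s\to t}\frac{|R_\phi(s)-R_\phi(t)|}{|s-t|^{1/2}}=\infty .$$

So, at almost every stochastic quadratic parameter, the conjecture of [BBS] holds without logarithms, while the logarithmic factor in (1.1) cannot be replaced by a constant.

Some hypothesis on $\phi$ is necessary, since invariance gives $\int(x+x^2)\,d\mu_t=t$. Among polynomials this is the only exception.

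**Theorem B.** *Let $\phi$ be a real polynomial not of the form $a_0+a_1(x+x^2)$, for instance $\phi(x)=x$. Then $\phi$ is nondegenerate at almost every $t\in\mathcal S$. Consequently, $R_\phi$ is neither differentiable nor $1/2$-Hölder on any subset of $\mathcal S$ of positive measure.*

To state the response formula, put
$$c_k=f_t^k(0),\qquad D_k=Df_t^{k-1}(c_1),\qquad J=\sum_{k\ge1}D_k^{-1}.$$
For an integer $M\ge2$ let
$$\mathcal G_M=\{t\in(1,2):\ |D_k|\ge M^{-1}e^{k/M}\text{ and }|c_k|\ge M^{-1}k^{-M}\text{ for all }k\ge1\},$$
and let $\mathcal G=\bigcup_M\mathcal G_M$. Given $t$, fix $b>t$ with $t-b^2>-b$.

**Theorem C.** *Let $t\in\mathcal G_M$ and let $\phi$ be Hölder. The limit $\rho_t(0)=\lim_{r\to0}\mu_t([-r,r])/2r$ exists and is positive, and the series*
$$V(x)=\sum_{n\ge0}\int_{-b}^x\frac{\phi(f_t^nz)-R_\phi(t)}{\sqrt{x-z}}\,dz\qquad(|x|\le b)$$
*converges in the sense of Cesàro. There is $\gamma'>0$ such that, as $\delta\to0$ with $t+\delta\in\mathcal G_M$,*
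$$R_\phi(t+\delta)-R_\phi(t)=\rho_t(0)\,\bigl[V(t+J\delta)-V(t)\bigr]+O(|\delta|^{1/2+\gamma'}).$$
*Both sides are $O(|\delta|^{1/2}\log(1/|\delta|))$.*

The last theorem concerns the parameters studied in [BS2].

**Theorem D.** *Let $t\in(1,2)$ be a mixing Misiurewicz–Thurston parameter whose critical orbit lands on a cycle of multiplier $\Lambda$. For every Hölder $\phi$ there are $\gamma'>0$ and a continuous function $\Pi$ on $\mathbb R\setminus\{0\}$, with $\Pi(\Lambda^2\delta)=\Pi(\delta)$, such that*
$$R_\phi(t+\delta)-R_\phi(t)=|\delta|^{1/2}\,\Pi(\delta)+O(|\delta|^{1/2+\gamma'})$$
*for $\delta$ in a set of density one at $0$.*

*(a) If the average of $\phi$ on the cycle differs from $R_\phi(t)$, then $\Pi\not\equiv0$. Hence $R_\phi$ is not differentiable at $t$ along any set of density one.*

*(b) If $\Lambda<0$, then $\Pi$ has a zero. Hence (1.2) holds on no set of density one.*

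Part (a) shows that the paradox discussed in [BS2] is strict: Whitney linear response fails although the susceptibility function is holomorphic at $1$ [JR]. Part (b) answers the density question of [BS2] when the multiplier is negative. We work with the response itself and make no claim about the conjectures of [BS2] on fractional susceptibility functions.

**Method.** The density $\rho_s$ has a square-root spike at each postcritical point. The contributions of these spikes telescope, which gives Theorem C and reduces the problem to a single map. The normalised increments of $V$ are almost invariant under the tangent dynamics, which gives the limit law. Finally, passing through the critical point doubles the strength of a logarithmic singularity of $\sum_n(\phi-R_\phi(t))\circ f_t^n$. Because the critical orbit is typical, this prevents $V$ from being $1/2$-Hölder.

Several ingredients are borrowed. The spike expansion goes back to Ruelle [R2], and Section 3 adapts the binding argument of [BC] and the smooth cutoffs of [BS1]. Birkhoff sums as distributions, and their Zygmund regularity, are studied in [GS]. Abel's identity was brought to this problem in [BS2]. Section 5 uses a version of hyperbolic times [ABV].

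## 2. Preliminaries

Fix $t\in\mathcal G_M$ and an $\alpha$-Hölder function $\phi$, with $0<\alpha\le1$. We usually drop the subscript $t$. Put $\gamma=\alpha/8$, $\bar\phi=\phi-R_\phi(t)$ and $S_ng=\sum_{j<n}g\circ f^j$. Let $\mathcal L$ be the push-forward of densities by $f$.

Let $I=[-b,b]\subset(-2,2)$. Fix a compact interval $I_0\subset\operatorname{int}I$ with $f_s(I)\subset\operatorname{int}I_0$ for all $s$ near $t$. Constants $C,c>0$ and $\theta\in(0,1)$ may change from line to line. They may depend on $t,M,\phi$, but never on the nearby parameter $s$.

Call $x\in I_0$ *typical* if its empirical measures converge to $\mu$ and
$$\frac1n\log|Df^n(x)|\longrightarrow\lambda:=\int\log|f'|\,d\mu .$$

We use the following known results. The first four hold at every Collet–Eckmann parameter, hence on $\mathcal G$.

**(F1)** The measure $\mu$ exists, is unique and ergodic, and $\lambda>0$. All cycles are repelling. The set $K$ is a cycle of closed intervals $K_0,\dots,K_{p-1}$ with disjoint interiors, and $0\in\operatorname{int}K_0$. Every subinterval of $K_j$ is mapped onto $K_j$ by an iterate of $f^p$ [dMvS]. The intervals of monotonicity of $f^n|_I$ have length at most $C\theta^n$ [NS].

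**(F2)** (Mañé; see [dMvS].) For each neighbourhood $W$ of $0$ there are $C,\theta$ with the following property. The set of $x\in I$ with $x,\dots,f^{n-1}x\notin W$ has measure at most $C\theta^n$, and $|Df^n|\ge C^{-1}\theta^{-n}$ on it.

**(F3)** ([KN], applied to the deepest renormalisation.) If $\Phi$ is $\alpha$-Hölder and $\int_{K_j}\Phi\,d\mu=0$ for every $j$, then
$$\Bigl|\int(\Phi\circ f^n)\,w\,d\mu\Bigr|\le C\theta^n\|\Phi\|_{C^\alpha}\|w\|_{\rm Lip}.$$

**(F4)** $J\ne0$ [Ts, Le].

**(F5)** Almost every $t\in\mathcal S$ belongs to $\mathcal G$ [AM1] and has a typical critical value $c_1$ [AM2].

**Lemma 1.** *Let $x_j=f^jx\ne0$ for $j<n$, and put $\Delta=\sum_{j<n}|Df^j(x)|/|x_j|$. If $|z-x|\le1/(10\Delta)$, then $|f^jz-x_j|\le|x_j|/5$ for $j<n$, and*
$$\frac12\le\frac{Df^j(z)}{Df^j(x)}\le2,\qquad\Bigl|\frac{D^2f^j(z)}{Df^j(z)}\Bigr|\le3\Delta\qquad(j\le n).$$

*Proof.* Suppose the ratio bound holds on this interval at all times less than $j$. Then $\sum_{i<j}|f^iz/x_i-1|\le2\Delta|z-x|\le1/5$. Since $Df^j(z)/Df^j(x)=\prod_{i<j}f^iz/x_i$, the bound holds at time $j$. Finally, $D^2f^j(z)/Df^j(z)=\sum_{i<j}Df^i(z)/f^iz$. ∎

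For $q\in L^1(\mathbb R)$ put
$$\omega(q,h)=\|q(\cdot+h)-q\|_1,\qquad[q]=\sup_{h\ne0}|h|^{-1/2}\omega(q,h),\qquad\|q\|_*=\|q\|_1+[q].$$
Let $\kappa(v)=v^{-1/2}$ for $v>0$ and $\kappa(v)=0$ otherwise. For $\sigma=\pm1$ define the spike
$$\kappa_{x,\sigma}(z)=1_I(z)\,\kappa(\sigma(x-z)).$$
Uniformly in $x\in\mathbb R$, we have $\|\kappa_{x,\sigma}\|_*\le C$ and $\|\kappa_{x+h,\sigma}-\kappa_{x,\sigma}\|_1\le4|h|^{1/2}$.

## 3. The invariant density

In this section only, $f,\mathcal L,c_k,D_k$ and $\sigma_k=\operatorname{sgn}D_k$ refer to a parameter $s\in\mathcal G_M$ close to $t$.

**Proposition 2.** *For such $s$ we have $\rho_s=\psi+\sum_{k\ge1}q_k$. Here $\psi\ge0$ is supported in $I_0$, $\operatorname{Lip}\psi\le C$ and $\psi(0)>0$. The function $q_k\ge0$ is supported within distance $|c_k|/5$ of $c_k$, and*
$$q_k(z)=|D_k|^{-1/2}\,e_k\bigl(\sqrt{|z-c_k|}\bigr)\,\kappa_{c_k,\sigma_k}(z),$$
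*where $e_k(0)=\psi(0)$, $|e_k(y)|+|ye_k'(y)|\le C$ and $\operatorname{Lip}e_k\le C4^k$.*

*Proof.* **Step 1: an induced operator.** Let $\tau_m=\min\{k:|D_k|\ge3^m\}$. Then $m/2<\tau_m\le Cm$ and $|D_{\tau_m}|\le4\cdot3^m$. If $N$ is large and $m\ge N$, then
$$\sum_{k\le\tau_m}|D_k|/|c_k|\le Cm^{M+1}3^m\le4^m/10.$$
Apply Lemma 1 at $c_1$. For $|y|\le2^{-m}$ and $1\le k\le\tau_m$ it gives
$$|f^ky-c_k|\le\frac{|c_k|}5,\qquad\frac12\le\frac{Df^{k-1}(fy)}{D_k}\le2,\qquad\Bigl|\frac{D^2f^{k-1}}{Df^{k-1}}(fy)\Bigr|\le4^m.\tag{3.1}$$

Let $\chi$ be smooth, even, nonincreasing on $[0,\infty)$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Put
$$w_m(y)=\chi(2^my)-\chi(2^{m+1}y)\quad(m\ge N),\qquad w_*(y)=1-\chi(2^Ny),\qquad\tau_*=1.$$
These functions form a partition of unity on $\mathbb R\setminus\{0\}$. By (3.1), on $\operatorname{supp}w_m$ we have
$$|Df^{\tau_m}|\ge\tfrac14(3/2)^m,\qquad|(w_m/Df^{\tau_m})'|\le C(4/3)^m.$$

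For $v$ supported in $I$, define $\mathcal Pv=\sum_i\mathcal L^{\tau_i}(w_iv)$, where $i\in\{*,N,N+1,\dots\}$. This operator is positive, preserves integrals, and produces functions supported in $I_0$. For $v\in C^1(\mathbb R)$,
$$(\mathcal Pv)'=\mathcal Qv'+\mathcal Rv,$$
where
$$\mathcal Qv=\sum_i\mathcal L^{\tau_i}\Bigl(\frac{w_iv}{Df^{\tau_i}}\Bigr),\qquad\mathcal Rv=\sum_i\mathcal L^{\tau_i}\Bigl(\Bigl(\frac{w_i}{Df^{\tau_i}}\Bigr)'v\Bigr).$$
Each term involves two inverse branches. The $m$-th terms of $\mathcal P,\mathcal Q,\mathcal R$ therefore have norm at most $C(8/9)^m$ on $L^\infty(I)$. So these operators are bounded, and
$$\|(\mathcal P^nv)'-\mathcal Q^nv'\|_\infty\le C^n\|v\|_\infty.\tag{3.2}$$

**Step 2: expansion.** We claim that, for suitable $N$ and $n_0$,
$$|\mathcal Q^{n_0}v|\le\tfrac14\mathcal P^{n_0}|v|.\tag{3.3}$$
It suffices to show that the derivative along any $n_0$ consecutive steps $y\mapsto f^{\tau_i}y$, with $y\in I\cap\operatorname{supp}w_i$, has modulus at least $4$.

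First take $s=t$. Call $x,\dots,f^{\ell-1}x$ a *free stretch* if all these points have modulus at least $2^{-N-1}$. By (F2), a free stretch satisfies $|Df^\ell(x)|\ge2a_N\lambda_N^\ell$, with $0<a_N\le1<\lambda_N$. If moreover $|f^\ell x|\le2^{-N}$, then
$$|Df^\ell(x)|\ge2cN^{-M},\tag{3.4}$$
with $c$ independent of the large integer $N$.

To prove (3.4), let $Z\ni x$ be the maximal interval of monotonicity of $f^\ell$ in $\mathbb R$. A finite endpoint of $f^\ell Z$ is a point $c_i$ such that $f^i$ is monotone between $0$ and $f^{\ell-i}x$. By (F1), $i\le CN$. So $f^\ell Z$ contains the $d$-neighbourhood of $f^\ell x$, where $d=c'N^{-M}\le1$. All critical values of $f^\ell$ are real, so the inverse branch extends holomorphically to the disc of radius $d$ about $f^\ell x$. Its values have modulus at most $3$. Cauchy's estimate gives $|Df^\ell(x)|\ge d/3$, proving (3.4).

For any fixed $n_0$, compactness shows that both estimates persist, without the factor $2$, for $\ell\le n_0$ and $s$ close to $t$.

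Fix $N$ with $\min(1,cN^{-M})\cdot\frac14(3/2)^N\ge2$. A free stretch of length $\ell\ge0$ followed by a step of index $m\ge N$ then expands by at least $\max(2,a_N\lambda_N^\ell)$. This is at least $\lambda_1^{\ell+1}$ for some $\lambda_1\in(1,\lambda_N]$ independent of $\ell$. Allowing for a final free stretch, $n_0$ steps expand by at least $a_N\lambda_1^{n_0}$. A large $n_0$ gives (3.3).

**Step 3: a Lipschitz fixed point.** By interpolation between $L^1$ and $L^\infty$, there is $a>1$ with $\|\mathcal P^{n_0}\|_{L^a}\le2$. Using (3.2), (3.3) and $\|v\|_\infty\le\varepsilon\|v'\|_a+C_\varepsilon\|v\|_1$, we get
$$\|(\mathcal P^{n_0}v)'\|_a\le\tfrac34\|v'\|_a+C\|v\|_1.$$
Fix a $C^1$ function $v_0\ge1_{I_0}$ supported in $I$. Iteration gives $\sup_n\|\mathcal P^nv_0\|_\infty\le C$. By positivity and (3.3), $\|\mathcal Q^{jn_0}\|_{L^\infty(I_0)}\le C4^{-j}$. Taking $j$ large in (3.2) gives $\sup_n\|(\mathcal P^nv_0)'\|_\infty\le C$.

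A subsequence of the Cesàro averages of $\mathcal P^nv_0$ therefore converges uniformly to a function $\psi=\mathcal P\psi\ge0$, with $\operatorname{Lip}\psi\le C$ and $\int\psi=\int v_0$.

Preimages of $0$ are dense by (F1), so $\psi(z)>0$ for one of them. If $\psi(y)w_i(y)>0$, then $\psi(f^{\tau_i}y)>0$. By (3.1), a sequence of such steps starting at $z$ cannot skip over a visit to $0$. Hence $\psi(0)>0$.

**Step 4: the spikes.** For $k\ge1$ let $m(k)$ be the least $m\ge N$ with $\tau_m>k$. Put $r_k=2^{-m(k)}$, so that $c4^{-k}\le r_k\le C\theta^k$. Put
$$\chi_k(y)=\chi(y/r_k),\qquad q_k=\mathcal L^k(\chi_k\psi).$$
Off $0$ we have $\chi_k=\sum_{\tau_i>k}w_i$. Thus $\mathcal L(\psi+\sum q_k)=\mathcal P\psi+\sum q_k$. After dividing $\psi$ by the total mass, which is at least $\int v_0$, uniqueness gives $\rho_s=\psi+\sum q_k$.

For $0\le y\le r_k$, write $f^k(\pm y)=c_k-D_k\vartheta(y)^2$ with $\vartheta\ge0$. By (3.1), $\vartheta'(0)=1$, $c\le\vartheta'\le C$ and $\operatorname{Lip}\vartheta'\le C/r_k$. Let $e$ be the even part of $\chi_k\psi$. A change of variables gives the stated formula for $q_k$, with
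$$e_k(y)=(e/\vartheta')\circ\vartheta^{-1}\bigl(y/|D_k|^{1/2}\bigr),$$
extended by zero. The bounds on $e_k$ follow from $|e|\le C$, $\operatorname{Lip}e\le C/r_k$ and $\operatorname{supp}e\subset[-r_k,r_k]$. ∎

We record the consequences we need. At distance $v$ from $c_k$ we have $|q_k|+v|q_k'|\le C\theta^kv^{-1/2}$. The remainder
$$q_k^0=q_k-\psi(0)|D_k|^{-1/2}\kappa_{c_k,\sigma_k}$$
satisfies $|q_k^0|+v|(q_k^0)'|\le C4^k$ inside $I$. Integrating separately over $v\le2|h|$ and $v>2|h|$ gives
$$\|q_k\|_*\le C\theta^k,\qquad\omega(q_k^0,h)\le C4^k|h|^{3/4},\qquad\|\rho_s\|_*+\|\rho_s\|_{3/2}\le C.\tag{3.5}$$

The support of $q_k$ meets $[-r,r]$ only if $k\ge cr^{-1/M}$. So $\rho_s(0)$, defined as in Theorem C, exists and equals $\psi(0)$. Moreover, for $\zeta_r(y)=\chi(y/r)/(r\int\chi)$,
$$\Bigl|\int\zeta_r\,d\mu_s-\rho_s(0)\Bigr|\le Cr.\tag{3.6}$$

Finally, $\rho_t$ is bounded below on an interval around $0$. Finitely many images of this interval cover $K_t$, so invariance gives $\rho_t\ge c$ on $K_t$. With (F2) and Birkhoff's theorem, it follows that Lebesgue almost every point of $I_0$ is typical.

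## 4. The response formula

From now on $f=f_t$ again.

**Lemma 3.** *If $\|q\|_*<\infty$, the series $u(q)=\sum_{n\ge0}\int_I(\bar\phi\circ f^n)\,q\,dx$ is Cesàro summable. If $\|q\|_1\le\varepsilon\le\frac12$, then*
$$|u(q)|\le C\|\phi\|_{C^\alpha}\,\varepsilon\log\frac{1+\|q\|_*}\varepsilon,\tag{4.1}$$
*where $C$ depends on $\phi$ only through $\alpha$. If $q$ is supported in $I$ and also $\|\mathcal L^nq\|_*<\infty$, then*
$$u(q)=u(\mathcal L^nq)+\int(S_n\bar\phi)\,q\,dx.\tag{4.2}$$

*Proof.* Normalise $\|\phi\|_{C^\alpha}=1$. The function $\Phi=p^{-1}S_p\bar\phi$ satisfies the hypothesis of (F3). Put $A_n(q)=\int_I(\Phi\circ f^n)\,q\,dx$. We show in three steps that
$$|A_n(q)|\le C\theta^n\|q\|_*.\tag{4.3}$$

First let $q$ be supported in $K$, with $\|q\|_{BV}\le1$. Then $q=w\rho$, where $w=q/\max(\rho,c)$ satisfies $\|w\|_\infty+[w]\le C$ by (3.5). Its mollification $w_\eta$ at scale $\eta$ satisfies $\|w_\eta\|_{\rm Lip}\le C/\eta$ and
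$$\|(w-w_\eta)\rho\|_1\le\|w-w_\eta\|_3\|\rho\|_{3/2}\le C\eta^{1/6}.$$
Thus $|A_n(q)|\le C(\theta^n/\eta+\eta^{1/6})$, which is exponentially small for $\eta=\theta^{n/2}$.

Next let $q$ be supported in $I$, with $\|q\|_{BV}\le1$. The operator $\mathcal L_0q=\mathcal L(1_{I\setminus K}q)$ is bounded on $BV$, and $\|\mathcal L_0^mq\|_1\le C\theta^m$ by (F2). We have
$$A_n(q)=\sum_{j<m}A_{n-j}(1_K\mathcal L_0^jq)+A_{n-m}(\mathcal L_0^mq).$$
Taking $m$ to be a small fixed fraction of $n$ gives exponential decay.

Finally, a general $q$ satisfies $\|q-q_\eta\|_1\le C\eta^{1/2}[q]$ and $\|1_Iq_\eta\|_{BV}\le C\|q\|_1/\eta$. Taking $\eta=\theta^{n/2}$ again proves (4.3).

Let $g=p^{-1}\sum_{j<p}S_j\bar\phi$. Then $p^{-1}\sum_{j<p}S_{n+j}\bar\phi=g+S_n\Phi$. Hence the Cesàro sum exists and equals $\int_Igq+\sum_nA_n(q)$. It follows that $|u(q)|\le C(n\|q\|_1+\theta^n\|q\|_*)$ for every $n\ge1$, which gives (4.1). Shifting the series gives (4.2). ∎

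Put $V_\sigma(x)=u(\kappa_{x,\sigma})$ for $x\in\mathbb R$, so that $V_+=V$ on $I$. These functions are bounded, and
$$|V_\sigma(x+h)-V_\sigma(x)|\le C|h|^{1/2}\log(1/|h|)\qquad(|h|\le\tfrac12).\tag{4.4}$$
For $\xi=(x,\sigma)$ define
$$H(\xi;h)=\frac{V_\sigma(x+\sigma h)-V_\sigma(x)}{|h|^{1/2}},\qquad T\xi=\bigl(fx,\ \sigma\operatorname{sgn}f'(x)\bigr).$$
The function $H$ is continuous for $h\ne0$.

**Lemma 4 (almost invariance).** *There is $\varepsilon_0>0$ such that, for $x\in I_0$ and $0<|h|\le\varepsilon_0x^4$,*
$$\bigl|H(\xi;h)-H(T\xi;|f'(x)|h)\bigr|\le C(|h|/x^4)^\gamma.$$

*Proof.* Let $d(z)=\kappa(h+\sigma(x-z))-\kappa(\sigma(x-z))$. Then $\int d=0$ and $\|d\|_1=4|h|^{1/2}$. Let $\hat f$ be the affine map tangent to $f$ at $x$. By the homogeneity of $\kappa$,
$$u(d)=|h|^{1/2}H(\xi;h),\qquad u(\hat f_*d)=|h|^{1/2}H(T\xi;|f'(x)|h).$$

Put $\ell=|h|^{2/3}$ and $d_0=1_{[x-\ell,x+\ell]}\,d$. For small $\varepsilon_0$ we have $2|h|\le\ell\le|x|/2$ and $\operatorname{supp}d_0\subset I$. Also $\|d-d_0\|_1\le C|h|\ell^{-1/2}=C\ell$. Hence
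$$\Bigl|\int\bar\phi\,d_0\Bigr|\le C(\ell^\alpha|h|^{1/2}+\ell).$$

On $[x-\ell,x+\ell]$, the map $\hat f^{-1}f(z)=z+(z-x)^2/(2x)$ has derivative $1+O(\ell/|x|)$ and moves points by at most $\ell^2/|x|$. Pushing forward either of the two truncated spikes in $d_0$ therefore multiplies it by $1+O(\ell/|x|)$, and moves its singularity and its truncation point by at most $\ell^2/|x|$. It follows that
$$\|\mathcal Ld_0-\hat f_*d\|_1\le C\bigl(\ell^{3/2}/|x|+\ell/|x|^{1/2}+\ell\bigr)\le C\ell/|x|^{1/2}.$$

By (4.2),
$$u(d)-u(\hat f_*d)=u(d-d_0)+\int\bar\phi\,d_0+u(\mathcal Ld_0-\hat f_*d).$$
All the $*$-norms involved are at most $C/|h|$. By (4.1), the right side divided by $|h|^{1/2}$ is at most
$$C\bigl(|h|^{2\alpha/3}+|h|^{1/6}|x|^{-1/2}\log(1/|h|)\bigr)\le C(|h|/x^4)^\gamma.\qquad∎$$

**Proof of Theorem C.** Let $s=t+\delta\in\mathcal G_M$. Since $f_t=f_s-\delta$, we have $\mathcal L\rho_s=\rho_s(\cdot+\delta)$. By (4.2),
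$$R_\phi(s)-R_\phi(t)=u\bigl(\rho_s-\rho_s(\cdot+\delta)\bigr).\tag{4.5}$$
By (3.5) and (4.1), this is at most $C\|\phi\|_{C^\alpha}|\delta|^{1/2}\log(1/|\delta|)$ in modulus. Apply this bound to $\zeta_r$ with $r=|\delta|^{1/8}$, and use (3.6). We get
$$|\rho_s(0)-\rho_t(0)|\le C|\delta|^{1/8}.\tag{4.6}$$

Let $n=\lfloor\eta\log(1/|\delta|)\rfloor$, where $\eta>0$ is a small constant. Write $\simeq$ for equality up to $O(|\delta|^{1/2+\gamma'})$ for some $\gamma'>0$. Mark the quantities belonging to $s$ with a tilde. By (3.5), the function
$$r_s=\rho_s-\rho_s(0)\sum_{k\le n}|\tilde D_k|^{-1/2}\kappa_{\tilde c_k,\tilde\sigma_k}$$
has bounded $*$-norm, and
$$\omega(r_s,\delta)\le C\bigl(4^n|\delta|^{3/4}+\theta^n|\delta|^{1/2}\bigr).$$
Also $\|\kappa_{x,\sigma}(\cdot+\delta)-\kappa_{x-\delta,\sigma}\|_1\le C|\delta|$ for $x\in I_0$. So (4.5) and (4.1) give
$$R_\phi(s)-R_\phi(t)\simeq\rho_s(0)\sum_{k\le n}|\tilde D_k|^{-1/2}\bigl[V_{\tilde\sigma_k}(\tilde c_k)-V_{\tilde\sigma_k}(\tilde c_k-\delta)\bigr].\tag{4.7}$$

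Let $J_k=\sum_{j\le k}D_j^{-1}$, with $J_0=0$. Then $\partial_tc_k=D_kJ_k=D_kJ_{k-1}+1$. Taylor's formula gives $\tilde D_k=D_k+O(C^k|\delta|)$ and
$$\tilde c_k=c_k+D_kJ_k\delta+O(C^k\delta^2),\qquad\tilde c_k-\delta=c_k+D_kJ_{k-1}\delta+O(C^k\delta^2).$$
In particular $\tilde\sigma_k=\sigma_k$ for $k\le n$. Next, apply Lemma 4 along $c_1,\dots,c_{k-1}$. For $k\le n$ and $|h|\le C|\delta|$ it gives
$$|D_k|^{-1/2}\bigl[V_{\sigma_k}(c_k+D_kh)-V_{\sigma_k}(c_k)\bigr]=V(t+h)-V(t)+O(C^k|\delta|^{1/2+\gamma}).$$
Together with (4.4), this shows that the $k$-th term of the sum in (4.7) is
$$V(t+J_k\delta)-V(t+J_{k-1}\delta)+O(C^k|\delta|^{1/2+\gamma}).$$
The sum telescopes. For small $\eta$ we obtain
$$R_\phi(s)-R_\phi(t)\simeq\rho_s(0)\bigl[V(t+J_n\delta)-V(t)\bigr].$$
Since $|J-J_n|\le C\theta^n$, estimates (4.4) and (4.6) finish the proof. ∎

## 5. Typical orbits

Write $x_j=f^jx$ and
$$E_n(x)=\sum_{j=1}^n\bigl(|x_{n-j}|^4\,|Df^j(x_{n-j})|\bigr)^{-\gamma}.$$
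This is a continuous function with values in $(0,\infty]$, and $E_m(x_{n-m})\le E_n(x)$ for $m\le n$.

There is $\varepsilon_1>0$ with the following properties. Suppose $x\in I_0$ and $E_n(x)r^\gamma\le\varepsilon_1$. Iterating Lemma 4 gives
$$\bigl|H(\xi;h/|Df^n(x)|)-H(T^n\xi;h)\bigr|\le CE_n(x)|h|^\gamma\qquad(0<|h|\le r).\tag{5.1}$$
Let $Q=Q(x,n,r)$ be the interval of radius $r/|Df^n(x)|$ centred at $x$. Then $|Q|\le32\,rE_n(x)^{1/\gamma}$, and on $Q$ we have
$$\frac12\le\frac{Df^n}{Df^n(x)}\le2,\qquad|Q|\,\Bigl|\frac{D^2f^n}{Df^n}\Bigr|\le1,\qquad E_n\le2E_n(x),\qquad\operatorname{osc}_QS_n\phi\le C.\tag{5.2}$$
Indeed, Lemma 1 applies because $\Delta\le8|Df^n(x)|E_n(x)^{1/\gamma}$. The last bound uses $\alpha\ge\gamma$.

Let $\varphi=\log|f'|$. Along a typical orbit $\varphi$ is uniformly integrable, directly from the definition:
$$\lim_{\eta\to0}\limsup_{N\to\infty}\frac1N\sum_{n<N,\ |x_n|<\eta}|\varphi(x_n)|=0.\tag{5.3}$$

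**Lemma 5.** *Let $x$ be typical. The upper density of $\{n:E_n(x)>A\}$ tends to $0$ as $A\to\infty$. The upper density of $\{n\ge m:E_n(x)>E_m(x_{n-m})+1\}$ tends to $0$ as $m\to\infty$.*

*Proof.* It suffices to show the following. For every $\varepsilon>0$ there is $c>0$ such that, outside a set of $n$ of upper density at most $\varepsilon$,
$$|x_{n-j}|^4\,|Df^j(x_{n-j})|\ge c\,e^{\lambda j/2}\qquad(1\le j\le n).$$

We use the elementary maximal inequality. If $b_i\ge0$ has upper mean $\varepsilon'$, then the set of $n$ for which $\sum_{i=n-j}^{n-1}b_i>\lambda j/4$ for some $j\le n$ has upper density at most $4\varepsilon'/\lambda$.

First take $b_i=4\bigl|\log|x_i|\bigr|\,1_{|x_i|<\eta}$. Its upper mean is small for small $\eta$, by (5.3). For nonexceptional $n$ we get $|x_{n-j}|^4\ge\eta^4e^{-\lambda j/4}$.

Next put $g_i=\log4-\varphi(x_i)\ge0$, with $g_i=0$ for $i<0$. Put $\bar g_i=L^{-1}\sum_{0\le l<L}g_{i-l}$ and $b_i=(\bar g_i-\log4+\lambda)_+$. By (5.3), the mean of $b_i$ is $\int(\lambda-S_L\varphi/L)_+\,d\mu$. This is small for large $L$, by the ergodic theorem. If $n+L$ is nonexceptional, then
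$$\sum_{i=n-j}^{n-1}g_i\le\sum_{i=n-j}^{n+L-1}\bar g_i\le(j+L)\bigl(\log4-\tfrac34\lambda\bigr).$$
Hence $|Df^j(x_{n-j})|\ge4^{-L}e^{3\lambda j/4}$. ∎

**Lemma 6.** *If $x$ is typical, the $T$-orbit of $(x,\sigma)$ equidistributes to the product $\hat\mu$ of $\mu$ and the uniform measure on $\{\pm1\}$.*

*Proof.* We use Furstenberg's argument for group extensions. Every limit of the empirical measures is $T$-invariant and projects to $\mu$, so it is at most $2\hat\mu$. It therefore suffices to prove that $\hat\mu$ is ergodic.

If it is not, there is a measurable $e:K\to\{\pm1\}$ with $e\circ f=e\cdot\operatorname{sgn}f'$ almost everywhere. Take a typical Lebesgue point of $e$ in $\operatorname{int}K$. By Lemma 5 and (5.2), arbitrarily small intervals around it are mapped with bounded distortion onto intervals of definite length. Passing to a limit, $e$ is almost everywhere constant on some interval in $K$.

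The same then holds on the successive images of that interval, up to and including the first one that has $0$ in its interior. But the equation for $e$ gives $e(-y)=-e(y)$ for almost every $y$ near $0$, a contradiction. ∎

**Lemma 7.** *There are $A_0$ and an open interval $B\subset K$ with the following property. For every typical $x$ and every nonempty open $O\subset B$, the set $\{n:x_n\in O,\ E_n(x)\le A_0\}$ has positive lower density.*

The point is that $A_0$ does not depend on $O$.

*Proof.* The closed set $\{E_m\le A\}$ contains $x_{n-m}$ whenever $E_n(x)\le A$. By Lemma 5, there is $A$ with $\mu\{E_m\le A\}\ge3/4$ for all $m$. Intersect this set with $K$ and remove a small fixed neighbourhood of $\partial K$. The resulting sets $Z_m$ have Lebesgue measure bounded below.

Fix $r$ so small that, for $z\in Z_m$, the interval $Q(z,m,r)$ lies in $K$ and satisfies (5.2). By Vitali's lemma, there is a disjoint family of these intervals with total length bounded below. The image of each under $f^m$ has length at least $r$. It therefore contains an interval from a fixed finite grid of mesh $r/2$.

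By the pigeonhole principle, one open grid interval $B$ serves for a subfamily of total length at least $c$, for infinitely many $m$. For these $m$, (5.2) and $\rho\ge c$ give
$$\mu\{z:f^mz\in O,\ E_m(z)<3A\}\ge c'|O|.$$
This set is open, so the orbit of $x$ visits it with lower frequency at least $c'|O|$. Take $m$ so large that the second set in Lemma 5 has upper density less than $c'|O|$. The lemma follows with $A_0=3A+1$. ∎

## 6. The critical point destroys 1/2-Hölder regularity

For an interval $Q\subset I$ put $\bar u(Q)=u(1_Q)/|Q|$, and write $\bar u(x,r)=\bar u([x-r,x+r])$. Abel's identity $\kappa*\kappa=\pi1_{(0,\infty)}$ gives
$$\int V_\sigma(x-\sigma y)\,\kappa(y)\,dy=\pi\,u\bigl(1_{\{z\in I:\ \sigma(x-z)>0\}}\bigr).\tag{6.1}$$
The exchange of sum and integral is justified by (4.3).

Write $\kappa_r''(y)=\kappa(y+r)+\kappa(y-r)-2\kappa(y)$. This function has integral zero and decays like $y^{-5/2}$. Taking second differences in (6.1) gives
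$$\pi\sigma\,u\bigl(1_{[x,x+r]}-1_{[x-r,x]}\bigr)=\int\bigl(V_\sigma(x-\sigma y)-V_\sigma(x)\bigr)\kappa_r''(y)\,dy.\tag{6.2}$$

**Proposition 8.** *Suppose that $c_1$ is typical and $\phi$ is nondegenerate at $t$. Then $V_+$ and $V_-$ are not both $1/2$-Hölder on the interval $B$ of Lemma 7.*

*Proof.* Suppose they are.

**Step 1: propagation.** Let $W$ be the open set of points of $\operatorname{int}I_0$ near which both functions are $1/2$-Hölder. For $x\in\operatorname{int}I_0\setminus\{0\}$, Lemma 4 shows that $x\in W$ if and only if $fx\in W$. The orbit of $c_1$ avoids $0$ and enters $B$, so $c_k\in W$ for all $k\ge1$.

By (F1), every point of $K$ lies on the forward orbit of a point of $B$. Either that orbit segment avoids $0$ before its last point, or its last point is some $c_k$. Hence $K\subset W$.

**Step 2: a Zygmund bound.** Since $V_+$ is bounded, $|V_+(x-y)-V_+(x)|\le C|y|^{1/2}$ for all $x$ in a neighbourhood of $K$ and all real $y$. Also $\int|y|^{1/2}|\kappa_r''(y)|\,dy=Cr$. For such $x$, (6.2) gives
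$$\bigl|u(1_{[x,x+r]}-1_{[x-r,x]})\bigr|\le Cr.\tag{6.3}$$

We deduce the following. If $x\in K$, $r$ is small, and $q$ is supported in $[x-r,x+r]$ with $\int q=1$ and $[q]<\infty$, then
$$|u(q)-\bar u(x,r)|\le Cr^{1/2}[q].\tag{6.4}$$
Let $q^{(j)}$ be the conditional expectation of $q$ on the $j$-th dyadic partition of this interval. Then $u(q^{(0)})=\bar u(x,r)$ and $\|q-q^{(j)}\|_1\le C(2^{-j}r)^{1/2}[q]$. Since $\|q^{(j)}\|_*=O_{q,r}(2^j)$, (4.1) gives $u(q^{(j)})\to u(q)$. By (6.3),
$$|u(q^{(j+1)}-q^{(j)})|\le C\|q^{(j+1)}-q^{(j)}\|_1.$$
Summing over $j$ proves (6.4).

We draw three consequences. First,
$$\bar u(x',r')=\bar u(x,r)+O(1)\qquad\text{if }|x'-x|\le r\text{ and }r/2\le r'\le2r.\tag{6.5}$$
Second, suppose $x\in K$, $E_n(x)\le A$, and $r$ is small in terms of $A$. Apply (4.2) to the normalised indicator of $Q(x,n,r)$. By (5.2), its image under $\mathcal L^n$ is supported within $2r$ of $x_n$ and has variation at most $C/r$. So (6.4) and (6.5) give
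$$\bar u\bigl(x,r/|Df^n(x)|\bigr)=\bar u(x_n,r)+S_n\bar\phi(x)+O(1).\tag{6.6}$$
Third, $q=\mathcal L(1_{[-r,r]}/2r)$ is supported in $[c_1-r^2,c_1]$ and has $[q]\le C/r$. Hence
$$\bar u(0,r)=\bar u(c_1,r^2)+O(1).\tag{6.7}$$
All three error terms are uniformly bounded.

**Step 3: doubling.** For $x\in K$ define
$$\beta(x)=\limsup_{L\to\infty}\frac1L\,\limsup_{r\to0}\bigl|\bar u(x,e^{-L}r)-\bar u(x,r)\bigr|.$$
By (6.5), $\beta$ is finite. By (6.6) with $n=1$, $\beta(fx)=\beta(x)$ for $x\ne0$. By (6.7),
$$\beta(0)=2\beta(c_1).$$

We claim that $\beta(c_1)\ge\beta(z)$ for every $z\in B$. Fix $L$ and a small $r$. Since $c_1$ is typical, Lemma 7 gives arbitrarily large $n$ with $|f^nc_1-z|<e^{-L}r$ and $E_n(c_1)\le A_0$. Put $r'=r/|Df^n(c_1)|$. By (6.5) and (6.6),
$$\bar u(c_1,e^{-L}r')-\bar u(c_1,r')=\bar u(z,e^{-L}r)-\bar u(z,r)+O(1).$$
As $r'\to0$ when $n\to\infty$, the claim follows.

The point $0$ has an iterated preimage in $B$, so $\beta(c_1)\ge\beta(0)=2\beta(c_1)$. Thus $\beta(c_1)=0$, and $\beta$ vanishes on $B$.

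By nondegeneracy, there is a point $z\in K$ of some period $n$ with $S_n\bar\phi(z)\ne0$. The numbers $E_{jn}(z)$ are bounded in $j$. Applying (6.6) at the times $jn$ gives
$$\beta(z)\ge\frac{|S_n\bar\phi(z)|}{\log|Df^n(z)|}>0.$$
But $z$ has an iterated preimage in $B$. The orbit of that preimage avoids $0$, because the critical orbit is infinite. Hence $\beta(z)=0$, a contradiction. ∎

## 7. The limit law

**Proposition 9.** *There is a probability $\nu$ on $\mathbb R$ such that $H(x,\sigma;\cdot)$ has logarithmic distribution $\nu$ for every typical $x$ and both signs $\sigma$. If $c_1$ is typical and $\phi$ is nondegenerate at $t$, then $\nu$ has unbounded support and no atoms.*

*Proof.* **Existence.** Let $\xi=(x,\sigma)$ with $x$ typical, and put $\ell_n=\log|Df^n(x)|$. For $A\ge2$, call $n$ *$A$-good* if $E_n(x)\le A$ and $|x_n|\ge1/A$. By Lemma 5 and (5.3),
$$\epsilon(A):=\limsup_{N\to\infty}\frac1N\sum_{n<N\text{ not }A\text{-good}}|\varphi(x_n)|\longrightarrow0\qquad(A\to\infty).$$

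Let $F$ be bounded and Lipschitz, and put $Y(\xi,\tau)=\frac12\sum_\pm F(H(\xi;\pm e^{-\tau}))$. With oriented integrals,
$$\int_L^{L+\ell_N}Y(\xi,\tau)\,d\tau=\sum_{n<N}\int_0^{\varphi(x_n)}Y(\xi,L+\ell_n+v)\,dv.$$
Define
$$G_L(x,\sigma)=\int_0^{\varphi(x)}Y\bigl((x,\sigma),L+v\bigr)\,dv.$$
If $n$ is $A$-good and $L$ is large in terms of $A$, then by (5.1) the $n$-th term of the sum equals $G_L(T^n\xi)+O_A(e^{-\gamma L})$.

The function $G_L$ is continuous off $x=0$ and is bounded by $\|F\|_\infty|\varphi|$. By Lemma 6 and (5.3), its Birkhoff averages tend to $\int G_L\,d\hat\mu$. Since $\ell_N/N\to\lambda$, we obtain
$$\limsup_{X\to\infty}\Bigl|\frac1X\int_0^XY(\xi,\tau)\,d\tau-\frac1\lambda\int G_L\,d\hat\mu\Bigr|\le C\epsilon(A)+C_Ae^{-\gamma L}.$$
Let $L\to\infty$ and then $A\to\infty$. The averages of $Y$ converge, and their limit is $\lim_L\lambda^{-1}\int G_L\,d\hat\mu$, which does not depend on $\xi$.

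It remains to check tightness. The intervals with endpoints $L+\ell_n$ and $L+\ell_{n+1}$, for $n<N$, cover $[L,L+\ell_N]$. Those for which $n$ is not $A$-good have total length at most $(\epsilon(A)+o(1))N$. On the others, $H(\xi;\pm e^{-\tau})$ is bounded in terms of $A$ and $L$, by (5.1). This proves the existence of $\nu$.

**Unbounded support.** Fix $Y_0>0$. By Proposition 8 and the boundedness of $V_\pm$, there are $z\in B$, a sign $\sigma'$ and arbitrarily small $h$ with $|H(z,\sigma';h)|>Y_0+1$. By continuity, this inequality holds for $(z,h)$ in a product $O\times O'$ of open intervals. We arrange that $O\subset B$, that $\{\log|h|:h\in O'\}$ has length less than $1$, and that (5.1) applies with error less than $1$ when $E_n\le A_0$ and $h\in O'$.

Let $x$ be typical. Changing the initial sign changes all later signs. So, by Lemma 7, for one choice of $\xi=(x,\sigma)$ the set
$$\mathcal N=\{n:\ T^n\xi\in O\times\{\sigma'\},\ E_n(x)\le A_0\}$$
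has positive upper density. For $n\in\mathcal N$ we have $|H(\xi;h)|>Y_0$ on $e^{-\ell_n}O'$.

These intervals have bounded overlap. Indeed, each $m<n$ with $|\ell_m-\ell_n|\le1$ contributes at least $(16e)^{-\gamma}$ to $E_n(x)$. Their union therefore has positive upper logarithmic density. Hence $\nu\{|y|\ge Y_0\}>0$.

**No atoms.** Suppose $\nu(\{y\})>0$, and fix a typical $x\in K$. For every $i\ge1$, the set $\{h:|H(x,+;h)-y|<1/i\}$ has lower logarithmic density at least $\nu(\{y\})$.

Choose $A$ with $\epsilon(A)<\lambda\nu(\{y\})/2$. Then choose $r$ with $Ar^\gamma\le\varepsilon_1$, and $L$ with $Ae^{-L}\le r/2$. The covering used for tightness gives $A$-good times $n_i\to\infty$ and a constant $c>0$ such that
$$\operatorname{Leb}\bigl\{|h|\le r/2:\ |H(x,+;he^{-\ell_{n_i}})-y|<1/i\bigr\}\ge c.\tag{7.1}$$

For $|h|\le r$, define
$$F_i(h)=e^{\ell_{n_i}/2}\bigl[V_+(x+he^{-\ell_{n_i}})-V_+(x)\bigr],\qquad\Psi_i(h)=f^{n_i}(x+he^{-\ell_{n_i}}).$$
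By (5.2), $\frac12\le|\Psi_i'|\le2$, and the second derivatives $\Psi_i''$ are uniformly bounded. Also by (5.2), we may apply (5.1) at the point $x+he^{-\ell_{n_i}}$. For small $h'$ this gives, uniformly in $i$,
$$\frac{F_i(h+h')-F_i(h)}{|h'|^{1/2}}=H\bigl(\Psi_i(h),\operatorname{sgn}\Psi_i';\,|\Psi_i'(h)|\,h'\bigr)+O(|h'|^\gamma).\tag{7.2}$$

By (4.4), the functions $F_i$ are equicontinuous, and $F_i(0)=0$. Along a subsequence, $F_i\to F_\infty$ uniformly and $\Psi_i\to\Psi_\infty$ in $C^1$. Equation (7.2) passes to the limit. By (7.1), $F_\infty(h)=y|h|^{1/2}$ on a set $Z$ of positive measure.

Since $\Psi_\infty$ is a diffeomorphism onto its image, we can choose a density point $h\in Z\setminus\{0\}$ for which $\Psi_\infty(h)$ is typical. The function $y|h|^{1/2}$ is smooth near this point. So the left side of the limit of (7.2) tends to $0$ as $h'\to0$ along a set of density one. By the existence part, applied at $\Psi_\infty(h)$, the measure $\nu$ is the Dirac mass at $0$. This contradicts its unbounded support. ∎

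**Proof of Theorem A.** The sets $\mathcal G_M$ are closed in $(1,2)$, and $R_\phi$ is continuous on each of them by Theorem C. By (F5) and Lebesgue's density theorem, almost every $t\in\mathcal S$ belongs to some $\mathcal G_M$, is a density point of it, and has a typical critical value. These conditions do not involve $\phi$. For such $t$, Theorem C gives
$$\frac{R_\phi(t+\delta)-R_\phi(t)}{|\delta|^{1/2}}=\rho_t(0)\,|J|^{1/2}\,H(c_1,+;J\delta)+o(1)$$
on a set of density one at $0$. Here $\rho_t(0)>0$, and $J\ne0$ by (F4).

A logarithmic distribution is unaffected by rescaling the variable, by adding $o(1)$, or by changes on a set of density zero. So Proposition 9 gives the assertions about the distribution.

A set of positive lower density has positive lower logarithmic density. As there is no atom at $0$, the set where (1.2) holds has logarithmic density arbitrarily close to $1$ when $C$ is large. This proves (a).

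As the support is unbounded, the set where the quotient exceeds any given bound in modulus has positive logarithmic density. This proves (b). ∎

## 8. Proof of Theorem B

We use the theorem of Bousch and Lau–Schleicher [Sc]. Over $\mathbb C(t)$, the Galois group of the points of exact period $n$ of $f_t$ acts as the full symmetric group on the set of $n$-cycles.

Suppose that a polynomial $\phi$ is degenerate at uncountably many $t\in\mathcal G$. We show that $\phi=a_0+a_1(x+x^2)$.

By (F1), an iterate of $f_t$ has a horseshoe in $K_t$. Hence $K_t$ contains two distinct cycles of exact period $n$ for infinitely many $n$. By the pigeonhole principle, there are arbitrarily large $n$ with the following property: for infinitely many $t$, two distinct $n$-cycles have the same $\phi$-sum.

For such $n$, let $\Sigma_i$ be the $\phi$-sums over the $n$-cycles, regarded as algebraic functions of $t$. The product $\prod_{i\ne j}(\Sigma_i-\Sigma_j)$ is Galois invariant and integral over $\mathbb C[t]$, so it is a polynomial. It has infinitely many zeros. Thus two of the $\Sigma_i$ coincide identically, and by the Galois action they all do.

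Now take $t$ real and large. The bounded orbits of $f_t$ then form a real full shift on two symbols. The invariant measures on the two fixed points and on the 2-cycle are limits of measures on cycles of exact period $n$, along any sequence $n\to\infty$. So $\phi$ has the same average on these three orbits.

The fixed points are the roots of $x+x^2=t$. Hence $\phi(x)=\phi(-1-x)$, so $\phi(x)=G(x+x^2)$ for a real polynomial $G$. The 2-cycle is $(1\pm w)/2$, where $w=\sqrt{4t-3}$, and on it $x+x^2=t\pm w$. Therefore
$$G(t+w)+G(t-w)=2G(t)$$
for all large $t$. A polynomial of degree at least two is eventually strictly convex or strictly concave, so $G$ is affine.

This proves the first assertion of Theorem B. The second follows from Theorem A(b), applied at almost any point of the given set. ∎

## 9. Proof of Theorem D

By the parameter exclusion in [ABP, Proposition 2.2], a mixing Misiurewicz–Thurston parameter is a density point of some $\mathcal G_M$ containing it. So Theorem C applies on a set of density one.

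Choose $j$ such that $\xi_*=T^j(c_1,+)=(z,\sigma)$ has $z$ periodic, say of period $P$. Then $T^{2P}\xi_*=\xi_*$, and Lemma 4 gives
$$H(\xi_*;h/\Lambda^2)=H(\xi_*;h)+O(|h|^\gamma)$$
for small $h$. Hence $\Pi_0(h)=\lim_iH(\xi_*;\Lambda^{-2i}h)$ exists, is continuous, and is invariant under $h\mapsto\Lambda^2h$. Moreover,
$$V_\sigma(z+\sigma h)-V_\sigma(z)=|h|^{1/2}\Pi_0(h)+O(|h|^{1/2+\gamma}).\tag{9.1}$$
This holds for all real $h\ne0$, since $V_\sigma$ and $\Pi_0$ are bounded. Theorem C and Lemma 4 now give the expansion, with
$$\Pi(\delta)=\rho_t(0)\,|J|^{1/2}\,\Pi_0(|D_{j+1}|J\delta).$$

Let $Q\ni z$ be a small interval and put $Q'=z+\Lambda(Q-z)$. The function $\mathcal L^P(1_Q/|Q|)$ differs from $1_{Q'}/|Q'|$ by $O(|Q|)$ in $L^1$. By (4.1) and (4.2),
$$\bar u(Q)=\bar u(Q')+S_P\bar\phi(z)+o(1)\qquad(|Q|\to0).\tag{9.2}$$

**(a)** By (6.1),
$$2\pi r\,\bar u(z,r)=\int\bigl(V_\sigma(z-\sigma y)-V_\sigma(z)\bigr)\bigl(\kappa(y+r)-\kappa(y-r)\bigr)\,dy.$$
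If $\Pi_0\equiv0$, the first factor of the integrand is $O(\min(1,|y|^{1/2+\gamma}))$. Then $\bar u(z,r)$ stays bounded as $r\to0$, and (9.2) forces $S_P\bar\phi(z)=0$.

So $\Pi\not\equiv0$ under the hypothesis of (a). For small $c>0$, the set $\{|\Pi|>c\}$ has positive lower density at $0$. This excludes differentiability along any set of density one.

**(b)** Put $d(r)=\bar u([z,z+r])-\bar u([z-r,z])$. If $\Lambda<0$, then (9.2) gives $d(r)=-d(|\Lambda|r)+o(1)$. On the other hand, (6.2) and (9.1) give
$$\pi\sigma\,d(r)=\int|y|^{1/2}\,\Pi_0(-ry)\,\kappa_1''(y)\,dy+O(r^\gamma).$$
Direct integration gives
$$\int_{-\infty}^0|y|^{1/2}\kappa_1''(y)\,dy=\frac\pi2,\qquad\int_0^\infty y^{1/2}\kappa_1''(y)\,dy=0.$$
Indeed, the second integral taken up to $Y$ equals
$$\sqrt{Y(Y+1)}+\sqrt{Y(Y-1)}-2Y+\operatorname{arcosh}\sqrt Y-\operatorname{arsinh}\sqrt Y,$$
which tends to $0$.

Average the formula for $d(r)$ over an interval of $\log r$ of length $2\log|\Lambda|$, and let $r\to0$. We obtain
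$$\int_1^{\Lambda^2}\Pi_0(h)\,\frac{dh}h=0.$$
So $\Pi$ has a zero. For every $c>0$, the set $\{|\Pi|<c\}$ then has positive lower density at $0$. This excludes (1.2) on any set of density one. ∎
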